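\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\R{\mathbf{R}}
\def\Z{\mathbf{Z}}
\def\one{\mathbf{1}}

\numberwithin{equation}{section}

\begin{document}

\title{The least number of cofactors $a/\gcd(a,b)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, as $a$ and $b$ range over a set of $n \geq 2$ positive integers, the ratio $a/\gcd(a,b)$ takes at least $n^{1/2}\exp(c\sqrt{\log n})$ values. This is best possible apart from the value of $c > 0$, and answers a question of Erd\H{o}s to that precision. For every fixed $d$ we also determine the order of magnitude of the minimum for integers composed of $d$ primes. The proof repeatedly splits the set of primes in two, after an application of the weak polynomial Freiman--Ruzsa theorem.
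\end{abstract}
\maketitle

\section{Introduction and outline of the proof}

For a finite set $\mathcal{A}$ of positive integers, put
\[ Q(\mathcal{A}) := \Big\{ \frac{a}{\gcd(a,b)} : a, b \in \mathcal{A} \Big\}. \]
Let $h(n)$ be the least value of $|Q(\mathcal{A})|$ when $|\mathcal{A}| = n$. Let $h_d(n)$ be the least value when, in addition, at most $d$ primes divide the product of the elements of $\mathcal{A}$. We shall prove two theorems about these functions.

\begin{theorem}\label{main}
There are absolute constants $c, C > 0$ such that, for all $n \geq 2$,
\[ n^{1/2} \exp\big(c \sqrt{\log n}\big) \leq h(n) \leq n^{1/2} \exp\big(C \sqrt{\log n}\big). \]
\end{theorem}

\begin{theorem}\label{fixed}
Define $\alpha_1 := 1$ and, for $d \geq 2$,
\begin{equation}\label{alpha-def} \alpha_d := \min_{1 \leq s < d} \frac{\alpha_s + \alpha_{d-s}}{1 + \alpha_s + \alpha_{d-s}}. \end{equation}
Then $h_d(n) \asymp_d n^{\alpha_d}$ for every $d \geq 1$.
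\end{theorem}

Several comments are in order.

\emph{1.} The problem of estimating $h(n)$ is due to Erd\H{o}s \cite{erdos}, and is number 539 in the list \cite{bloom}. Erd\H{o}s and Szemer\'edi showed that $n^{1/2} \ll h(n) \ll n^{1-c}$, and a construction of Freiman and Lev, presented by Granville and Roesler \cite{gr}, gives $h(n) \ll n^{2/3}$. Recently Schmitt et al.\ \cite[Theorem A.1]{pc} recorded the bounds
\[ \tfrac12 \big(1 + \sqrt{8n - 7}\big) \leq h(n) \leq n^{1/2} \exp\big(C\sqrt{\log n}\big), \]
found by their system ProofCouncil, and left open where in this range $h(n)$ lies. The new part of Theorem \ref{main} is therefore the lower bound. We know of no earlier proof that $h(n)/n^{1/2}$ is unbounded.

\emph{2.} The first few exponents in Theorem \ref{fixed} are as follows.
\[ \begin{array}{c|cccccccc}
d & 1 & 2 & 3 & 4 & 5 & 6 & 7 & 8 \\ \hline
\alpha_d & 1 & 2/3 & 5/8 & 4/7 & 31/55 & 26/47 & 67/123 & 8/15
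\end{array} \]
The case $d = 2$ is in \cite{gr}. Holzman, Lev and Pinchasi \cite{hlp} proved that $h_3(n) \gg n^{3/5}$ and $h_4(n) \gg n^{6/11} (\log n)^{-2/11}$. As far as we know, the correct exponent had not been determined for any $d \geq 3$.

\emph{3.} The sets giving the upper bounds are a variant of the ``separated suspension'' of \cite{pc}. We save one coordinate at each step, and allow the two factors to be different. Bollob\'as and Leader announced in 2009 that the exponent $2/3$ is not optimal for $h(n)$. According to \cite{pc} that work is unpublished, and we do not know what bounds it contains.

\emph{4.} For fixed $d$ we show rather more: there is a single $b \in \mathcal{A}$ for which $a/\gcd(a,b)$ takes $\gg_d n^{\alpha_d}$ values as $a$ ranges over $\mathcal{A}$. Nothing of this kind holds uniformly in $d$. Indeed, if $M$ is square-free and $\mathcal{A} = \{ M/p : p \mid M \}$, then each $b$ gives at most two values. \vspace*{8pt}

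\emph{Notation.} Logarithms are to base $2$, and implied constants are absolute unless a subscript indicates otherwise. We write $[d] = \{1, \dots, d\}$. For $v \in \R^d$, let $v^+$ be the vector with coordinates $\max(v_i, 0)$, and let $v^- := (-v)^+$, so that $v = v^+ - v^-$. For $S \subset [d]$, let $\pi_S$ be the projection onto the coordinates in $S$. The \emph{$S$-fibres} of a set $B \subset \R^d$ are the equivalence classes of $B$ under the relation of agreeing in all coordinates outside $S$. In particular, the $\emptyset$-fibres are single points.\vspace*{8pt}

\emph{Strategy.} Following \cite{gr}, we replace each integer by the vector of exponents in its prime factorisation. If $a$ and $b$ correspond to $x$ and $y$, then $a/\gcd(a,b)$ corresponds to $(x-y)^+$. Write
\[ D(A) := \{ (x - y)^+ : x, y \in A \}. \]
This set is unchanged by translating $A$. Hence $h_d(n)$ is the least value of $|D(A)|$ over $n$-element sets $A \subset \Z^d$, and $h(n) = \min_d h_d(n)$.

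We work with differences from a single point. For a finite set $B \subset \R^d$ and $x \in B$, put
\[ p_B^+(x) := |\{ (y - x)^+ : y \in B \}|, \qquad p_B^-(x) := |\{ (y - x)^- : y \in B \}|, \]
and define the \emph{excess} of $B$ to be
\[ E(B) := \frac{1}{|B|} \max_{x \in B} p_B^+(x) p_B^-(x). \]
Given $x$, the vectors $(y-x)^+$ and $(y-x)^-$ determine $y$, and both lie in $D(B)$. Therefore
\begin{equation}\label{trivial} 1 \leq E(B) \leq |D(B)|^2/|B|. \end{equation}
Call a finite non-empty set $A \subset \R^d$ \emph{$L$-regular} if, for every $S \subset [d]$, the sizes of any two $S$-fibres of $A$ differ by a factor of at most $L$. Most of our work goes into the following statement.

\begin{proposition}\label{regular-prop}
Let $A \subset \R^d$ be $L$-regular, with $|A|$ larger than some absolute constant. Then
\[ \max \big( d, \log L, \log E(A) \big) > \tfrac{1}{20} \sqrt{\log |A|}. \]
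\end{proposition}

Here is the idea. Let $\Lambda$ be the maximum on the left. A set $B$ of small excess has two complementary families of fibres, each of size roughly $|B|^{1/2}$, and the geometric mean of their excesses is not much more than $E(B)$. We pass repeatedly to one family or the other, choosing so that the excess stays under control while the number of free coordinates decays like $2^{-t}$ after $t$ steps. After $\log \Lambda + O(1)$ steps only a point remains. As each step does little more than halve the logarithm of the size, we must have had $\log |A| \ll \Lambda^2$.

The second ingredient reduces the general case to this one.

\begin{proposition}\label{reduction}
Let $A \subset \Z^m$ be finite with $|A| \geq 2$, and define $K$ by $|D(A)|^2 = K|A|$. Then $K \geq \frac32$. Moreover, for some $d$ and $L$ there is an $L$-regular set $A' \subset \Z^d$ with
\[ |A'| \geq K^{-O(1)} |A| \quad \text{and} \quad \max\big(d, \log L, \log E(A')\big) \ll \log K. \]
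\end{proposition}

To deduce the lower bound in Theorem \ref{main}, take $|A| = n$; we need $\log K \gg \sqrt{\log n}$. For bounded $n$ this follows from $K \geq \frac32$. If $|A'| < n^{1/2}$ then even $\log K \gg \log n$. In the remaining case we apply Proposition \ref{regular-prop} to $A'$.

Proposition \ref{regular-prop} is proved in Sections \ref{split-sec} and \ref{iter-sec}, and Proposition \ref{reduction} in Section \ref{finish-sec}. Theorem \ref{fixed} is proved in Section \ref{fixed-sec}, which also recovers the upper bound in Theorem \ref{main}.

\section{Splitting the coordinates in two}\label{split-sec}

We begin by observing that differences supported on disjoint sets of coordinates can be combined. Discarding points on sparse lines and then pairing a horizontal with a vertical difference is the idea of the planar lower bound in \cite{gr}. The following form of it is suitable for iteration.

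\begin{lemma}\label{corner}
Let $B \subset \R^d$ be finite and let $S, T \subset [d]$ be disjoint. Write $F(x)$ for the $S$-fibre of $B$ containing $x$. Let $G$ be a subset of a $T$-fibre of $B$, and let $z \in G$. Then
\[ p_B^+(z) \geq p_G^+(z) \min_{x \in G} p_{F(x)}^+(x), \]
and the same holds with $p^-$ in place of $p^+$.
\end{lemma}
\begin{proof}
If $x \in G$ and $y \in F(x)$, then $y - x$ is supported on $S$ and $x - z$ is supported on $T$. Hence
\[ (y - z)^+ = (y - x)^+ + (x - z)^+, \]
and the left-hand side determines both terms on the right. Choose one $x \in G$ for each value of $(x-z)^+$, and then one $y \in F(x)$ for each value of $(y-x)^+$. The resulting vectors $(y-z)^+$ are distinct. Negative parts are treated in the same way.
\end{proof}

For the rest of this section and the next, fix an $L$-regular set $A \subset \R^d$ and write $\ell := 1 + \log |A|$. The integers from $1$ to $|A|$ are covered by at most $\ell$ intervals of the form $[Q, 2Q)$. For $\delta > 0$ and $R \subset [d]$, we say that $(B,R)$ is a \emph{$\delta$-piece} if $B$ is contained in an $R$-fibre $\Phi$ of $A$ and $|B| \geq \delta |\Phi|$.

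\begin{lemma}\label{split}
Let $(B,R)$ be a $\delta$-piece, and put $\eta := 2^{-|R|}/(4\ell^2)$. Then there is a partition $R = S \cup T$, in which a part may be empty, and there are $\eta\delta$-pieces $(B_S, S)$ and $(B_T, T)$, such that
\begin{equation}\label{split-excess} E(B_S) E(B_T) \leq 4 \eta^{-2} E(B)^2 \end{equation}
and
\begin{equation}\label{split-size} \min(|B_S|, |B_T|) \geq \frac{\eta^2 \delta}{L} \Big( \frac{|B|}{E(B)} \Big)^{1/2}. \end{equation}
\end{lemma}

It will be essential that $L$ and $\delta$ do not appear in \eqref{split-excess}, and that the exponent of $E(B)$ there is exactly $2$.

\begin{proof}
Write $N := |B|$ and $E := E(B)$. By the pigeonhole principle there are $U$ and a set $B' \subset B$, with $|B'| \geq N/\ell$, on which $U/2 \leq p_B^+(x) < U$. Define $V$ by
\begin{equation}\label{uv} UV = 2EN. \end{equation}
Then $p_B^+(x) \leq U$ and $p_B^-(x) \leq V$ for all $x \in B'$. \vspace*{8pt}

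\emph{Choice of the partition.} Give the pair $(x,y) \in B' \times B'$ the label $\{ i \in R : y_i \geq x_i \}$. Some label $S$ occurs for at least $2^{-|R|} |B'|^2$ pairs. Set $T := R \setminus S$. Since the points of $B$ agree outside $R$, the $S$-fibres of any subset of $B$ are the level sets of $\pi_T$, and its $T$-fibres are the level sets of $\pi_S$.

There is an $x \in B'$ for which the set $Y$ of all $y \in B'$ such that $(x,y)$ has label $S$ satisfies $|Y| \geq 2^{-|R|} N/\ell = 4\ell\eta N$. For $y \in Y$, the vector $(y-x)^+$ determines $\pi_S(y)$, and $(y-x)^-$ determines $\pi_T(y)$. Thus
\begin{equation}\label{proj-y} |Y| \geq 4\ell\eta N, \qquad |\pi_S(Y)| \leq U, \qquad |\pi_T(Y)| \leq V. \end{equation}
Fixing the second member of the pair instead, we get a set $X \subset B'$ with
\begin{equation}\label{proj-x} |X| \geq 4\ell\eta N, \qquad |\pi_S(X)| \leq V, \qquad |\pi_T(X)| \leq U. \end{equation}
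\vspace*{0pt}

\emph{The sizes of the fibres.} By \eqref{uv}, \eqref{proj-y} and \eqref{proj-x}, one of $X$ and $Y$ has an $S$-fibre of size at least
\[ \frac{4\ell\eta N}{\min(U,V)} \geq \frac{4\ell\eta N}{(2EN)^{1/2}} \geq \eta (N/E)^{1/2}. \]
As $A$ is $L$-regular, \emph{every} $S$-fibre of $A$ has size at least $\eta L^{-1} (N/E)^{1/2}$. The same argument applies to $T$-fibres. Consequently \eqref{split-size} holds for any $\eta\delta$-pieces $(B_S,S)$ and $(B_T,T)$, and it remains to choose these so that \eqref{split-excess} holds. \vspace*{8pt}

\emph{Choice of the pieces.} Call $F \subset Y$ \emph{$S$-admissible} if $(F,S)$ is an $\eta\delta$-piece and $|F| \geq \eta N/V$. Call $G \subset Y$ \emph{$T$-admissible} if $(G,T)$ is an $\eta\delta$-piece and $|G| \geq \eta N/U$. We claim that
\begin{equation}\label{claim} \text{every $W \subset Y$ with $|W| \geq 2\eta N$ contains admissible sets of both kinds.} \end{equation}
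Indeed, $W$ has at most $V$ fibres in the direction $S$, by \eqref{proj-y}. Those of size less than $\eta N/V$ therefore contain fewer than $\eta N$ points in all. Let $\Phi$ be the $R$-fibre of $A$ containing $B$. Distinct $S$-fibres of $W$ lie in distinct $S$-fibres of $A$, all of which are contained in $\Phi$. So those which fail to be $\eta\delta$-pieces contain fewer than $\eta\delta|\Phi| \leq \eta N$ points in all. Some $S$-fibre of $W$ has neither defect, and it is $S$-admissible. The argument for $T$ is identical, and \eqref{claim} follows.

In particular $Y$ itself contains admissible sets of both kinds. Let $B_S$ be an $S$-admissible set of least excess, and let $B_T$ be a $T$-admissible set of least excess. \vspace*{8pt}

\emph{The bound for the excesses.} For $x \in Y$ let $F(x)$ be the $S$-fibre of $Y$ containing $x$, and put $q^{\pm}(x) := p^{\pm}_{F(x)}(x)$. Call $x$ \emph{rich} if
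\[ q^+(x) q^-(x) \geq E(B_S) \frac{\eta N}{V}. \]
Every $S$-admissible set $F$ contains a rich point. For there is $x \in F$ with $p_F^+(x) p_F^-(x) = E(F)|F|$, and we have $F \subset F(x)$, $E(F) \geq E(B_S)$ and $|F| \geq \eta N/V$. By \eqref{claim}, fewer than $2\eta N$ points of $Y$ fail to be rich. Hence, by \eqref{proj-y}, at least $2\ell\eta N$ points are rich.

A second use of the pigeonhole principle gives a number $Q$ and a set $W$ of at least $2\eta N$ rich points on which $Q \leq q^+(x) < 2Q$. Then
\begin{equation}\label{qpm} q^+(x) \geq Q \quad \text{and} \quad q^-(x) \geq E(B_S) \frac{\eta N}{2QV} \qquad (x \in W). \end{equation}
By \eqref{claim} again, $W$ contains a $T$-admissible set $G$. There is $z \in G$ with
\begin{equation}\label{zpm} p_G^+(z) p_G^-(z) = E(G)|G| \geq E(B_T) \frac{\eta N}{U}. \end{equation}
Apply Lemma \ref{corner} to $Y$, once for each sign. Using \eqref{qpm}, \eqref{zpm} and \eqref{uv}, we obtain
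\[ EN \geq p_Y^+(z) p_Y^-(z) \geq E(B_S) E(B_T) \frac{\eta^2 N^2}{2UV} = E(B_S) E(B_T) \frac{\eta^2 N}{4E}. \]
This is \eqref{split-excess}.
\end{proof}

\section{Regular sets of small dimension}\label{iter-sec}

We now prove Proposition \ref{regular-prop}. Put $\Lambda := \frac{1}{20} \sqrt{\log |A|}$, and suppose for a contradiction that $d$, $\log L$ and $\log E(A)$ are all at most $\Lambda$. Let $k$ be the least integer with $2^k > 5\Lambda$, and let $\lambda := \log (8\ell^2)$. Since $\ell = 1 + 400\Lambda^2$, both $k$ and $\lambda$ are $O(\log \Lambda)$. As $|A|$ is large, we may assume that
\begin{equation}\label{k-bounds} k \geq 1, \qquad 2^k \leq 10 \Lambda, \qquad k \lambda \leq \Lambda. \end{equation}

We construct $\delta_t$-pieces $(B_t, R_t)$ for $0 \leq t \leq k$, starting from $(B_0, R_0) := (A, [d])$ and $\delta_0 := 1$. Write
\[ r_t := |R_t|, \qquad e_t := \log E(B_t), \qquad \Psi_t := e_t + (2 + 2^t) r_t. \]
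Given $(B_t, R_t)$, apply Lemma \ref{split}. Its parameter $\eta = \eta_t$ satisfies $\log(2/\eta_t) = r_t + \lambda$, and we set $\delta_{t+1} := \eta_t \delta_t$. The lemma offers two candidates for $(B_{t+1}, R_{t+1})$. The average of $r_{t+1}$ over the two is $r_t/2$, and by \eqref{split-excess} the average of $e_{t+1}$ is at most $e_t + r_t + \lambda$. So the average of $\Psi_{t+1}$ is at most
\[ e_t + r_t + \lambda + (1 + 2^t) r_t = \Psi_t + \lambda. \]
Choose a candidate for which $\Psi_{t+1} \leq \Psi_t + \lambda$.

We have $\Psi_0 = e_0 + 3d \leq 4\Lambda$. By \eqref{k-bounds}, it follows that $\Psi_t \leq 5\Lambda$ for all $t \leq k$. Recalling from \eqref{trivial} that $e_t \geq 0$, we deduce that
\begin{equation}\label{er} e_t \leq 5\Lambda \quad \text{and} \quad r_t \leq 5\Lambda \, 2^{-t} \qquad (0 \leq t \leq k). \end{equation}
In particular $r_k < 1$. Thus $R_k$ is empty, and $B_k$ is a single point.

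On the other hand, the pieces cannot shrink so quickly. For $t < k$, the bounds \eqref{k-bounds} and \eqref{er} give
\[ \log (1/\eta_t) \leq d + \lambda \leq 2\Lambda, \qquad \log (1/\delta_{t+1}) \leq \sum_{j \leq t} (r_j + \lambda) \leq 11\Lambda. \]
Put $b_t := \log |B_t|$. Since $\eta_t^2 \delta_t = \eta_t \delta_{t+1}$, inequality \eqref{split-size} yields
\[ b_{t+1} \geq \tfrac12 (b_t - e_t) - 2\Lambda - 11\Lambda - \log L \geq \tfrac12 b_t - 17\Lambda. \]
Equivalently, $b_{t+1} + 34\Lambda \geq \frac12 (b_t + 34\Lambda)$. As $b_k = 0$, we conclude that
\[ 400 \Lambda^2 = b_0 \leq 2^k \cdot 34\Lambda \leq 340 \Lambda^2. \]
This contradiction proves Proposition \ref{regular-prop}.

\section{Completing the lower bound}\label{finish-sec}

It remains to prove Proposition \ref{reduction}. We use two results from additive combinatorics. The first is Pl\"unnecke's inequality \cite[Section 6.5]{tv}: if $A, B$ are finite non-empty subsets of an abelian group and $|A + B| \leq K|A|$, then $|B + B| \leq K^2 |A|$. The second is the weak polynomial Freiman--Ruzsa theorem over $\Z$. It is due to Gowers, Green, Manners and Tao \cite[Theorem 1.3]{ggmt}, building on \cite{gmt}.

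\begin{theorem}\label{pfr}
There are absolute constants $C_1, C_2$ with the following property. If $A \subset \Z^m$ is finite and non-empty and $|A + A| \leq M|A|$, then $A$ has a subset of size at least $M^{-C_1} |A|$ whose affine span has dimension at most $C_2 \log M$.
\end{theorem}

Regularity will come from a simple deletion argument.

\begin{lemma}\label{regularise}
Let $B \subset \R^d$ be finite and non-empty, with $|B - B| \leq M|B|$. Then $B$ has a $2^{d+1} M$-regular subset of size at least $|B|/2$.
\end{lemma}
\begin{proof}
For $S \subset [d]$, let $N_S$ be the number of $S$-fibres of $B$, and let $\Phi$ be one of them. As $u$ runs over a set of representatives for the $S$-fibres, the sets $u - \Phi \subset B - B$ are disjoint, since they differ in the coordinates outside $S$. Hence
\begin{equation}\label{fibre-upper} |\Phi| \leq M |B|/N_S. \end{equation}

Now start with $B$. Whenever the current set has, for some $S$, an $S$-fibre with fewer than $|B|/(2^{d+1} N_S)$ points, delete that fibre. For each of the $2^d$ choices of $S$ this happens at most $N_S$ times, so at most $|B|/2$ points are deleted altogether. In the set which remains, every $S$-fibre has at least $|B|/(2^{d+1} N_S)$ points and satisfies \eqref{fibre-upper}.
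\end{proof}

\begin{proof}[Proof of Proposition \ref{reduction}]
The identity $x - y = (x-y)^+ - (y-x)^+$ shows that $A - A \subset D(A) - D(A)$. Thus
\[ 2|A| - 1 \leq |A - A| \leq |D(A)|^2 = K|A|. \]
In particular $K \geq \frac32$, so that constant factors may be absorbed into powers of $K$.

Pl\"unnecke's inequality, with $B = -A$, gives $|A + A| \leq K^2 |A|$. By Theorem \ref{pfr} there is $A_1 \subset A$ with $|A_1| \geq K^{-O(1)} |A|$ whose affine span has dimension $O(\log K)$. A linear subspace of $\R^m$ of dimension $r$ projects injectively onto some $r$ of the coordinates. We may therefore choose $I \subset [m]$, of size $d$ with $1 \leq d \ll \log K$, such that $\pi_I$ is injective on $A_1$. Let $B := \pi_I(A_1) \subset \Z^d$.

Taking positive parts commutes with $\pi_I$, so $D(B) = \pi_I(D(A_1))$. It follows that
\[ |B - B| \leq |D(B)|^2 \leq |D(A)|^2 \leq K^{O(1)} |B|. \]
Lemma \ref{regularise} now gives an $L$-regular set $A' \subset B$ with $|A'| \geq |B|/2 \geq K^{-O(1)} |A|$ and $L = 2^{d+1} K^{O(1)} = K^{O(1)}$. Finally, \eqref{trivial} gives $E(A') \leq |D(B)|^2/|A'| \leq K^{O(1)}$.
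\end{proof}

The lower bound in Theorem \ref{main} is now established.

\section{A bounded number of primes, and further remarks}\label{fixed-sec}

In this section we prove Theorem \ref{fixed}. Note first that $\frac12 < \alpha_d \leq 1$ for all $d$, by induction from \eqref{alpha-def}. The lower bound is contained in the following result, which also justifies the fourth comment in the introduction.

\begin{proposition}\label{fixed-lower}
For each $d \geq 1$ there is $c_d > 0$ such that every finite non-empty $A \subset \R^d$ contains a point $z$ with $p_A^+(z) \geq c_d |A|^{\alpha_d}$.
\end{proposition}

Since the constants may now depend on $d$ in any way, we can use the next lemma in place of regularity. It is known (see \cite{afk, bl}), but the proof is short. The \emph{box spanned by} $u, v \in \R^d$ is the set of all $y$ such that $y_i$ lies between $u_i$ and $v_i$, inclusive, for every $i$.

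\begin{lemma}\label{box}
For each $d$ there is $\gamma_d > 0$ such that every finite non-empty $A \subset \R^d$ has points $u, v$ spanning a box which contains at least $\gamma_d |A|$ points of $A$.
\end{lemma}
\begin{proof}
By the Erd\H{o}s--Szekeres theorem \cite{es}, any sequence of $j^2$ reals has a weakly monotone subsequence of length $j$. Applying this to each coordinate in turn, we see that among any $N := 3^{2^d}$ points of $\R^d$ there are three, one of which lies in the box spanned by the other two.

Let $n := |A|$. If $n < N$, take $u = v$. Otherwise, double counting shows that $A$ contains at least $\binom{n}{3}/\binom{N}{3}$ such triples. Some pair of points of $A$ then spans a box containing at least $(n-2)/(3\binom{N}{3})$ further points of $A$. In either case $\gamma_d = N^{-3}$ is admissible.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fixed-lower}]
We use induction on $d$. For $d = 1$ take $z = \min A$. Let $d \geq 2$, and put $P := \max_{z \in A} p_A^+(z)$. Take $u, v$ as in Lemma \ref{box}, and let $B$ be the set of points of $A$ in the box they span, so that $m := |B| \geq \gamma_d |A|$. Let $S := \{ i : u_i \leq v_i \}$ and $T := [d] \setminus S$. For $y \in B$, the vector $(y-u)^+$ determines $\pi_S(y)$, and $(y-v)^+$ determines $\pi_T(y)$. Hence
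\[ |\pi_S(B)| \leq P, \qquad |\pi_T(B)| \leq P. \]
If $S$ or $T$ is empty then $m \leq P$, which suffices because $\alpha_d \leq 1$. Suppose then that $s := |S|$ and $t := |T|$ are both positive.

Write $F(x)$ for the $S$-fibre of $B$ containing $x$, and call $x$ \emph{poor} if $p^+_{F(x)}(x) < c_s (m/2P)^{\alpha_s}$. Each $S$-fibre contains fewer than $m/2P$ poor points. Otherwise we could regard its poor points as a subset of $\R^s$, and the inductive hypothesis would show that one of them is not poor. There are at most $P$ such fibres, so at least $m/2$ points of $B$ are not poor.

These points lie in at most $P$ different $T$-fibres. Hence some $T$-fibre of $B$ contains a set $G$ of at least $m/2P$ points, none of them poor. By the inductive hypothesis in dimension $t$, there is $z \in G$ with $p_G^+(z) \geq c_t (m/2P)^{\alpha_t}$. Writing $\sigma := \alpha_s + \alpha_t$, we obtain from Lemma \ref{corner} that
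\[ P \geq p_B^+(z) \geq c_s c_t (m/2P)^{\sigma}. \]
Therefore $P \gg_d |A|^{\sigma/(1+\sigma)} \geq |A|^{\alpha_d}$.
\end{proof}

For the matching examples we must keep track of the whole difference set as well. The construction adapts the one in \cite[Appendix A]{pc}. For $d = 2$ it produces a diagonal strip, like the example of Freiman and Lev.

\begin{proposition}\label{fixed-upper}
Let $C_d := 3^{2d-1}$. For every $d \geq 1$ and every real $x \geq 1$ there is a finite set $A \subset \Z^d$ with
\[ |A| \geq x, \qquad |A - A| \leq C_d x, \qquad |D(A)| \leq C_d x^{\alpha_d}. \]
\end{proposition}
\begin{proof}
For $d = 1$ take $A = \{1, \dots, \lceil x \rceil\}$. For $d \geq 2$, choose $s + t = d$ attaining the minimum in \eqref{alpha-def}. Put
\[ \sigma := \alpha_s + \alpha_t > 1, \qquad y := x^{1/(1+\sigma)}, \qquad J := \lceil y^{\sigma - 1} \rceil, \]
so that $y^{\sigma} = x^{\alpha_d}$. By induction there are sets $F \subset \Z^s$ and $G \subset \Z^t$ satisfying the proposition with $y$ in place of $x$. Let $M$ be an integer exceeding the absolute value of every coordinate of every element of $F - F$ and $G - G$. With $\one$ denoting an all-ones vector of the appropriate length, define
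\[ A := \{ (f + jM\one, \; g - jM\one) : f \in F, \ g \in G, \ 0 \leq j < J \} \subset \Z^d. \]
By the choice of $M$ these points are distinct, so $|A| \geq y^{\sigma - 1} y^2 = x$. Also
\[ |A - A| \leq (2J - 1) |F - F| |G - G| \leq 3 C_s C_t y^{\sigma + 1} = C_d x. \]

Consider the positive part of the difference of the points with parameters $(f,g,j)$ and $(f',g',j')$. If $j = j'$, it lies in $D(F) \times D(G)$. If $j > j'$, it equals $(f - f' + (j - j')M\one, 0)$. If $j < j'$, it equals $(0, g - g' + (j' - j)M\one)$. Hence
\begin{align*}
|D(A)| &\leq |D(F)| |D(G)| + (J-1) \big( |F - F| + |G - G| \big) \\
&\leq (C_s C_t + C_s + C_t) y^{\sigma} \leq C_d x^{\alpha_d}. \qedhere
\end{align*}
\end{proof}

Taking $x = n$ and passing to an $n$-element subset, we get $h_d(n) \leq 9^d n^{\alpha_d}$. Together with Proposition \ref{fixed-lower}, this proves Theorem \ref{fixed}.

The function $x \mapsto x/(2x-1)$ is convex for $x \geq 1$. It follows from \eqref{alpha-def}, by induction, that
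\[ \alpha_d \geq \frac{d}{2d-1} = \frac12 + \frac{1}{4d-2}, \]
with equality when $d$ is a power of two. Choosing a power of two with $\sqrt{\log n} \leq d \leq 2\sqrt{\log n}$, we find that
\[ h(n) \leq 9^d n^{1/2 + 1/(2d)} \leq n^{1/2} \exp\big(O(\sqrt{\log n})\big), \]
which is the upper bound in Theorem \ref{main}.

We close with two remarks. First, the lower bound in Theorem \ref{main} does not follow from Propositions \ref{reduction} and \ref{fixed-lower}. The constant $\gamma_d$ in Lemma \ref{box} is doubly exponentially small in $d$, which is useless when $d$ is near $\sqrt{\log n}$. This is why Section \ref{split-sec} treats the two signs together and uses regularity to balance the fibres.

Second, we have not shown that $\log \big( h(n)/n^{1/2} \big)/\sqrt{\log n}$ tends to a limit. Our value of $c$ depends on the constants in Theorem \ref{pfr}, and we would not expect this argument to give the best one.

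\end{document}
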